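\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\theoremstyle{definition}
\newtheorem{nn}{}[section]
\newcommand{\HH}{\mathbb H}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\PSL}{\mathrm{PSL}_2(\mathbb R)}
\newcommand{\bk}{\boldsymbol\kappa}

\begin{document}

\title{On the disappearance of cusp forms through degeneration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
Let $M_\ell$ be a real-analytic family of finite volume hyperbolic Riemann
surfaces in which a simple closed geodesic of length $\ell$ is pinched. We
prove that, for all but countably many $\ell$, every Maass cusp form on
$M_\ell$, and every multiplicity among cusp forms, is forced by a hidden
symmetry. No genericity is required of the family, and nothing is assumed
about the spectrum of its limit. In particular, take any surface which is
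not a proper cover of an orbifold, and vary the length of any one of its
simple closed geodesics. Then, apart from countably many lengths, the
Eisenstein series and their residues span all of $L^2$ if the surface has
cusps, and the spectrum is simple if the surface is compact.
\end{abstract}

\section{Introduction}

\begin{nn}
\textbf{Spectral expansions.} Let $M=\Gamma\backslash\HH$ be a non-compact
hyperbolic Riemann surface of finite volume. One part of $L^2(M)$ is spanned
by the parabolic Eisenstein series and their residues, and its orthogonal
complement is spanned by Maass cusp forms. Garbin, Jorgenson and Munn
\cite{GJM}, and independently Falliero \cite{Fa}, showed how the first part
arises: when a geodesic is pinched, a multiple of its hyperbolic Eisenstein
series converges, for ${\rm Re}(s)>1$, to parabolic Eisenstein series.

One would also like to know how much of the spectrum the Eisenstein series
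account for along such a family. For congruence groups, Selberg proved that
cusp forms dominate. Outside arithmetic, the only general source of cusp
forms which is known is symmetry. For example, an eigenfunction which is odd
under a reflection fixing every cusp has no constant terms. Can a cusp form
persist along a degenerating family for any other reason?
\end{nn}

\begin{nn}
\textbf{Cusp forms under deformation.} Phillips and Sarnak \cite{PS} gave a
criterion for a deformation to destroy a cusp form, which led to the
conjecture that a generic surface has few cusp forms or none; see \cite{Sa}.
Luo \cite{Lu} verified the criterion for a positive proportion of Hecke--Maass
forms, and Petridis and Risager \cite{PR} found criteria of higher order.
Spectral limits under pinching were studied in \cite{Ji}, \cite{Ju2} and
\cite{Wo1}. Wolpert \cite{Wo2} and Judge \cite{Ju1} used degeneration to
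destroy cusp forms in special families, under unproved hypotheses on the
multiplicities in the spectrum of the limit surface. Hillairet and Judge
\cite{HJ} obtained an unconditional result for the Neumann problem on
triangles with one cusp, by a detailed study of one particular family. When
the curvature is allowed to vary there are infinitely many parameters, and
generic simplicity and generic absence of cusp forms are theorems of
Uhlenbeck \cite{Uh} and Colin de Verdi\`ere \cite{CdV}.
\end{nn}

\begin{nn}
\textbf{The main results.} Fix a pants decomposition of a connected surface,
compact or not, and select one or more of its curves. By a \emph{degenerating
family} we mean a path $M_\ell=\Gamma_\ell\backslash\HH$, $0<\ell<\ell_0\le
\infty$, in Teichm\"uller space with the following Fenchel--Nielsen
coordinates. The selected curves, called the \emph{pinching geodesics}, have
length $\ell$. The other lengths are positive real-analytic functions on
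$[0,\ell_0)$, and all twist angles are real-analytic functions on
$[0,\ell_0)$.

The \emph{hidden symmetries} of $\Gamma$ are the isometries $h$ of $\HH$,
orientation preserving or not, such that $h\Gamma h^{-1}$ is commensurable
with $\Gamma$. They form a group $\Gamma^*$. A subscript $P$ denotes the
stabilizer of a parabolic fixed point $P$. On a compact surface, every
non-constant eigenfunction counts as a cusp form.

\medskip\noindent{\bf Main Theorem.} {\it Let $M_\ell$ be any degenerating
family. For all but countably many $\ell$, the group $\Gamma=\Gamma_\ell$ has
finite index in $\Gamma^*$, and the following statements hold.
\begin{itemize}
\item[i)] A non-constant $L^2$ eigenfunction $\phi$ on $M_\ell$ is a cusp
form if and only if, for every parabolic fixed point $P$ and all $z\in\HH$,
\begin{equation}\label{main}
\sum_{h\in\Gamma_P\backslash\Gamma^*_P}\phi(hz)=0 .
\end{equation}
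\item[ii)] For each cuspidal eigenvalue, the $\Gamma^*$-translates of the
real cusp forms with that eigenvalue span an irreducible real representation
of $\Gamma^*$.
\item[iii)] Suppose that some member of the family is not a proper cover of a
hyperbolic orbifold, orientable or not. If $M_\ell$ is non-compact, then it
has no cusp forms. If $M_\ell$ is compact, then its spectrum is simple.
\end{itemize}}

\noindent{\bf Explanation of (i).} The constant term at $P$ of the sum in
(\ref{main}) is $[\Gamma^*_P:\Gamma_P]$ times that of $\phi$. So (\ref{main})
is the elementary way in which symmetry produces cusp forms, and the theorem
says that there is no other. Note that a statement about generic points of
Teichm\"uller space would give no information about a prescribed curve, since
the curve might lie inside the exceptional set.
\end{nn}

\begin{nn}
\textbf{Outline of the paper.} Section 2 contains background material. In
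section 3 we show that the single parameter $\ell$ does the work of
infinitely many. Each Fourier mode of the collar contributes a divergent
series in $\ell$. The Stokes phenomenon of these series forces a cusp form
which persists along the family to persist when the modes are perturbed
independently. In section 4 we examine the second variation in two large
modes. It is dominated by the shortest arcs joining the pinching geodesics,
and Ratner's theorem converts its vanishing into a symmetry. The use of the
Stokes phenomenon to exclude analytic relations goes back to Ramis and is
modelled here on \cite{RSS}. The use of poles of Eisenstein series to detect
the dissolving of cusp forms follows \cite{PS} and \cite{PR}.
\end{nn}

\section{Background material}

\begin{nn}
\textbf{Basic notation.} The Laplacian $\Delta$ is non-negative. We write
$\lambda=s(1-s)$ and $s=\frac12+\nu$. For $\lambda>0$ we take
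$\nu\in i[0,\infty)\cup(0,\frac12)$, so that $0<{\rm Re}(s)<1$. An
\emph{automorphic form} is an eigenfunction on $M$ of polynomial growth in the
cusps. Those with a given eigenvalue $\lambda>0$ form a finite dimensional
space and are $O(e^{d_{\rm hyp}(z,i)})$ on $\HH$. Throughout,
$$
\ep=\ell/2\pi,\qquad q=e^{-\pi/\ep},
$$
and we use $\ep$ and $\ell$ interchangeably as the parameter.
\end{nn}

\begin{nn}\label{fam}
\textbf{Degenerating families.} The cylinder which covers $M_\ell$ along a
pinching geodesic has the metric
$$
\rho^2(dy^2+d\vt^2),\qquad \rho=\ep/\sin\ep y,\qquad 0<y<\pi/\ep,\quad
\vt\in\mathbb R/2\pi\mathbb Z .
$$
The distance $r$ from the geodesic satisfies $\cosh r\,\sin\ep y=1$. A cusp
has the same metric with $\rho=1/y$. For $y_0$ large and $\ep$ small, remove
from $M_\ell$ the \emph{inner collars} $y_0<y<\pi/\ep-y_0$ and the cusp ends
$y>y_0$, and let $Y$ be what remains. At each of the two ends of a collar we
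measure $y$ from that end.

We identify $Y$ with a fixed compact surface by piecewise smooth maps which
preserve $(y,\vt)$ near the boundary. This can be done so that the metric, as
a bounded tensor, extends holomorphically to a disc about $\ep=0$. Indeed, the
seams of a pair of pants with boundary lengths $\ell_j$ lie on three geodesics
whose unit normals in Minkowski space have the inner products
$-\cosh(\ell_j/2)$. This Gram matrix stays non-degenerate when some $\ell_j$
vanish, so the truncated hexagons vary analytically up to and across $\ep=0$.
The twists are realized by shears of annuli in $Y$.
\end{nn}

\begin{nn}\label{sym}
\textbf{Hidden symmetries.} There are countably many isomorphisms between
finite index subgroups of $\pi_1(M_\ell)$. Such an isomorphism is induced by
an isometry of $\HH$ exactly when it preserves the squares of the traces in
$\Gamma_\ell$. This happens either for countably many $\ell$ or for all
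$\ell$, and in the second case the isometry is unique and analytic in $\ell$.
Hence there is an analytic family of isomorphic groups
$\Gamma^*_\ell\supset\Gamma_\ell$ which, outside a countable set, are the full
groups of hidden symmetries. The group $\Gamma_\ell$ is non-arithmetic when
$\cosh(\ell/2)$ is transcendental, so the index is finite by Margulis'
commensurator theorem \cite[Chapter IX]{Ma}. An element of $\Gamma^*_\ell$
maps a lift of a pinching geodesic to a lift of a closed geodesic of length
$O(\ell)$. For small $\ell$, it therefore permutes the lifts of the pinching
geodesics.
\end{nn}

\begin{nn}\label{br}
\textbf{Branches of cusp forms.} The pseudo-Laplacian of \cite{CdV} has
discrete spectrum, and every cusp form is one of its eigenfunctions. Its
eigenvalues and eigenfunctions can be chosen real-analytic on $(0,\ell_0)$;
see \cite[Chapter VII]{Ka} and \cite[section 3]{HJ}. By Green's formula, the
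lifts to $\HH$ of an analytic family of cusp forms are analytic in $(\ell,z)$.

Group together the eigenfunctions which have the same eigenvalue function
$\lambda(\ell)>0$. The cusp forms in their span are the kernel of an analytic
linear map. Off a discrete set, this kernel is the fibre of an analytic vector
bundle $\mathcal C_\ell$ of cusp forms over $(0,\ell_0)$. If
$\mathcal C_\ell\ne0$ we call $(\lambda(\ell),\mathcal C_\ell)$ a
\emph{branch}. We call $\ell$ \emph{ordinary} if the cuspidal eigenspaces of
$M_\ell$ are exactly the fibres of the branches, and $\Gamma_\ell^*$ is the
full group of hidden symmetries. All but countably many $\ell$ are ordinary.

The next lemma is a weak form of results of Wolpert \cite{Wo1} and Judge
\cite{Ju2}. We include a proof in our setting.
\end{nn}

\begin{nn}\label{bdd}
\textbf{Lemma.} {\it For every branch,
$\liminf_{\ep\to0}\lambda(\ep)<\infty$.}
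\end{nn}

\begin{proof}
Suppose that $\lambda\to\infty$. Put $x=\ep\cot\ep y=\ep\sinh r$, with $r$
signed. Then $\rho^2=x^2+\ep^2$, and the collar metric is
$\rho^{-2}dx^2+\rho^2d\vt^2$. For a real unit vector $\phi\in\mathcal C_\ell$
and a small fixed $a$, the first variation formula gives
\begin{equation}\label{HF}
\frac{d\lambda}{d\ep}=2\ep\int_{|x|<a}(\phi_x^2-\rho^{-4}\phi_\vt^2)\,dx\,d\vt
+O(\lambda).
\end{equation}
Let $u$ be $\phi$ minus its mean in $\vt$, and let $\chi$ be a fixed cutoff
equal to $1$ on $|x|\le a$. Since $\Delta u=\lambda u$,
$$
\int\chi^2\rho^{-4}\phi_\vt^2\le\int|\nabla(\chi u/\rho)|^2
=\int\bigl(\lambda\chi^2\rho^{-2}+|\nabla(\chi/\rho)|^2\bigr)u^2
\le(\lambda+C)\lambda .
$$
So $(1/\lambda)'\le C\ep+C/\lambda$, and integration from $0$ gives
$\lambda\ep^2\ge c>0$.

Now let $\eta\lambda$ be the Dirichlet integral of $\phi$ outside
$|x|\le\ep$. By (\ref{HF}), $(\log(\lambda\ep^2))'\ge\eta/\ep-C$, and in
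particular $\lambda=O(\ep^{-2})$. Each Fourier coefficient of $\phi$,
multiplied by $\sqrt{\cosh r}$, solves
$-v''+\beta v/\cosh^2r=(\lambda-\frac14)v$ for some $\beta>0$. The standard
non-concentration estimate at a barrier top \cite{CP}, \cite{BZ} states that,
for large $\lambda$ and uniformly in $\beta$,
$$
\int_{|r|<2}|v|^2\le C\log\lambda\int_{2<|r|<5}|v|^2 .
$$
(For $\beta/\lambda$ near $1$, this follows from Stone's formula and the bound
$O(h^{-1}|\log h|)$ of \cite{ABR} for the cut-off semiclassical resolvent. For
other values there is no trapping, and the logarithm is not needed.) Thus
$\phi$ has mass at least $c/\log\lambda$ outside $|r|\le2$. Apply the identity
$\int\chi|\nabla\phi|^2=\int(\lambda\chi-\frac12\Delta\chi)\phi^2$ with a
cutoff which is $0$ on $|r|\le1$ and $1$ outside $|r|\le2$. It gives
$\eta\ge c/\log(1/\ep)$. Hence $\int_0\eta\,d\ep/\ep$ diverges and
$\lambda\ep^2\to0$, a contradiction.
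\end{proof}

\begin{nn}\label{sec}
\textbf{Functions on sectors.} Let
$\Sigma=\{0<|\ep|<\ep_0,\ -\pi/4<\arg\ep<5\pi/4\}$. We use two classical facts
about bounded holomorphic functions with values in a Banach space; see
\cite{Ba}.

\emph{Watson's lemma:} such a function on $\Sigma$, or on $-\Sigma$, vanishes
identically if it is $O(e^{-c/\ep})$ on the positive axis.

\emph{The Ramis--Sibuya theorem:} if $F$ on $\Sigma$ and $\tilde F$ on
$-\Sigma$ differ by $O(e^{-c/|\ep|})$ on both components of the overlap, then
$F$ has an asymptotic power series of Gevrey order one. If that series is
zero, then $F$ is exponentially small on the positive axis, so $F\equiv0$.
\end{nn}

\begin{nn}\label{dyn}
\textbf{Orbit closures.} Let $\PSL$ act diagonally on
$\prod_j\Lambda_j\backslash\PSL$, where the $\Lambda_j$ are finitely many
lattices. By Ratner's theorem \cite{Ra}, the closure $\Omega$ of the orbit of
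the identity coset is a homogeneous space of finite volume. It is the whole
product if the $\Lambda_j$ are pairwise non-commensurable, because a connected
subgroup containing the diagonal is a product of diagonals. By a theorem of
Shah \cite[Theorem 1.4]{Sh}, any unstable horocycle segment in this orbit
becomes equidistributed in $\Omega$ when it is expanded by the geodesic flow.
\end{nn}

\section{Stability of cusp forms}

In this section we fix a branch and, using Lemma \ref{bdd}, a sequence
$\ep_j\to0$ with $\lambda(\ep_j)\to\lambda_0\ge0$. The variable $\lambda$
ranges over a small closed disc $D$ about $\lambda_0$. We first choose $y_0$
large, then $D$ small, and then all remaining radii small.

\begin{nn}\label{coll}
\textbf{The collar equation.} The Fourier coefficients of index $\pm m$ of an
eigenfunction satisfy
\begin{equation}\label{ode}
u''=(m^2-\lambda\rho^2)u .
\end{equation}
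Put $W(u,v)=uv'-u'v$ and $k=im/\ep$. The solution which is asymptotic to $y^s$
at $y=0$ is
$$
I_s=\rho^{-s}\,{}_2F_1\bigl(\tfrac{s+k}2,\tfrac{s-k}2;s+\tfrac12;
\sin^2\ep y\bigr).
$$
Let $N$ be the operator on solutions with $NI_s=\nu I_s$ and
$NI_{1-s}=-\nu I_{1-s}$, that is,
\begin{equation}\label{N}
Nu=-\tfrac12\bigl(W(u,I_{1-s})I_s+W(u,I_s)I_{1-s}\bigr).
\end{equation}
As a matrix acting on Cauchy data at $y_0$, it is holomorphic in $\lambda\in D$
and in $\ep^2$ near $0$. A termwise estimate of the series gives
$\|N\|\le C^m$ for $m\ge1$.

For $\ep>0$, let $v_m^+$ and $v_m^-$ be the solutions which are even and odd
about $y=\pi/2\ep$. For $m\ge1$ and $\ep\in\Sigma$, define
$u_m=e^{-my}h(y)$ by
$$
h(y)=1-\lambda\int_y^\infty\frac{1-e^{-2m(t-y)}}{2m}\,\rho(t)^2h(t)\,dt .
$$
The integral runs along a ray $y_0+e^{i\psi}\mathbb R_+$ with $|\psi|\le\pi/3$
and $\pi/12\le\psi+\arg\ep\le11\pi/12$. On this ray $|\rho(t)|\le C/|t|$, so
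the equation can be solved by iteration. The solution is holomorphic on
$\Sigma\times D$, satisfies $-u_m'(y_0)/u_m(y_0)=m+O(1)$ uniformly, and tends
to a multiple of $\sqrt yK_\nu(my)$ as $\ep\to0$. Since (\ref{ode}) is even in
$\ep$, we also have the solution $\tilde u_m(\ep)=u_m(-\ep)$ on $-\Sigma$.
Finally, put
$$
\kappa(x)=\frac1{2\nu}\log\frac{1+ie^{i\pi\nu}x}{1+ie^{-i\pi\nu}x},
\qquad S=\frac{I_s-I_{1-s}}{2\nu}.
$$
Both are even in $\nu$ and holomorphic in $\lambda$.
\end{nn}

\begin{nn}\label{conn}
\textbf{Lemma.} {\it The following identities hold up to non-zero constant
factors.
\begin{itemize}
\item[a)] For $m\ge1$ and $\ep>0$,
$$
v_m^\pm=e^{\kappa(\pm q^m)N}u_m,\qquad
\tilde u_m=e^{(\kappa(q^m)+\kappa(-q^m))N}u_m .
$$
The second identity persists for $|\arg\ep|<\pi/4$.
\item[b)] If $\lambda_0<\frac14$, then
$v_0^\pm=I_{1-s}+\ep^{2\nu}c_\pm(\lambda)I_s$. If $\lambda_0\ge\frac14$, then
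$v_0^\pm=e^{(\log\ep+c_\pm(\lambda))N}S$. In each case $c_\pm$ is holomorphic
on $D$ and real for real $\lambda$.
\end{itemize}}
\end{nn}

\begin{proof}
With $p=0$ for the even solution and $p=1$ for the odd one,
\begin{align*}
v_m^\pm&=\rho^{-s}\cos^p\!\ep y\;
{}_2F_1\bigl(\tfrac{p+s+k}2,\tfrac{p+s-k}2;p+\tfrac12;\cos^2\ep y\bigr),\\
u_m&=e^{-my}(1-e^{2i\ep y})^s\,{}_2F_1(s,s+k;1+k;e^{2i\ep y}).
\end{align*}
Write $R(aI_s+bI_{1-s})=a/b$. For generic $\nu$, Gauss' connection formula and
the duplication formula for the gamma function give
$$
R(v_m^\pm)=\ep^{2\nu}\frac{\Gamma(-\nu)}{\Gamma(\nu)}
\frac{\Gamma(\frac{p+s+k}2)\Gamma(\frac{p+s-k}2)}
{\Gamma(\frac{p+1-s+k}2)\Gamma(\frac{p+1-s-k}2)},\qquad
R(u_m)=\Bigl(\frac{\ep}{2i}\Bigr)^{2\nu}\frac{\Gamma(-\nu)}{\Gamma(\nu)}
\frac{\Gamma(s+k)}{\Gamma(1-s+k)} .
$$
By the duplication and reflection formulas,
$$
\frac{R(v_m^\pm)}{R(u_m)}
=e^{i\pi\nu}\,\frac{\sin\frac\pi2(p+1-s-k)}{\sin\frac\pi2(p+s-k)}
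=e^{2\nu\kappa(\pm q^m)} .
$$
Since $e^{zN}$ multiplies $R$ by $e^{2\nu z}$, the first identity in (a)
follows for generic $\nu$, and then for all $\nu$ by continuity. For real
$\ep$ and $\lambda$ we have $\tilde u_m=\overline{u_m}$ and
$\overline{\kappa(q^m)}=-\kappa(-q^m)$. The second identity follows from the
first by conjugation and analytic continuation.

Part (b) is the formula for $R(v_0^\pm)$. For the second case, note that
$-\ep^{-2\nu}R(v_0^\pm)$ equals $1$ at $\nu=0$, has modulus $1$ on the
imaginary axis, and is inverted by $\nu\mapsto-\nu$.
\end{proof}

\begin{nn}\label{bvp}
\textbf{A boundary problem.} Define $A:H^1(Y)\to H^1(Y)'$ by the symmetric
bilinear form
$$
A(f,g)=\int_Y(\nabla f\cdot\nabla g-\lambda fg)
+\int_{\partial Y}(\mathcal Df)\,g\,d\vt .
$$
Here $\mathcal D$ acts as follows on the Fourier modes $\pm m$. Write
$d(u)=-u'(y_0)/u(y_0)$. On the cusp circles, $\mathcal D$ multiplies by
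$d(\sqrt yK_\nu(my))$ if $m\ge1$, and by $i/y_0$ if $m=0$. On the two circles
which bound an inner collar, it multiplies the even and odd parts by numbers
$d_m^+$ and $d_m^-$ of size $m+O(1)$. The operator $A$ is a compact
perturbation of a coercive one, so it is Fredholm of index zero.

We call $d_m^\pm=d(v_m^\pm)$ the \emph{geometric values}. Let
$\mathcal E\subset H^1(Y)'$ be spanned by the integrals over the cusp circles.
For the geometric values, the solutions of $Af=e\in\mathcal E$ are the
restrictions of the automorphic forms. The functional $e$ records the numbers
$(y\partial_y+i)f_0(y_0)$, where $f_0$ runs through the constant terms in the
cusps.
\end{nn}

\begin{nn}\label{pole}
\textbf{Lemma.} {\it Let $\ep\ge0$ and let $\lambda_1$ be real. Suppose that
the $d_m^\pm$ are holomorphic near $\lambda_1$, and are real with negative
derivative at $\lambda_1$. Then $\ker A(\lambda_1)$ is spanned by real
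functions annihilated by $\mathcal E$, and $-\partial_\lambda A$ is positive
definite on these real functions. The inverse $A^{-1}$ has at most a simple
pole at $\lambda_1$. Its residue has range $\ker A(\lambda_1)$ and vanishes on
$\mathcal E$.}
\end{nn}

\begin{proof}
If $Af=0$, then ${\rm Im}\,A(f,\bar f)=0$ shows that $\mathcal E$ annihilates
$f$, and so $A\bar f=0$. For $u=\sqrt yK_\nu(my)$, Green's formula gives
$\partial_\lambda d(u)=-u(y_0)^{-2}\int_{y_0}^\infty\rho^2u^2<0$. This proves
the positivity. As $A$ is symmetric, it follows that $\partial_\lambda A$ maps
the kernel isomorphically onto the cokernel. Hence the pole is simple, with
residue $-\sum\phi_j\otimes\phi_j$ for a basis of the kernel which is
orthonormal for $-\partial_\lambda A$.
\end{proof}

By the same computation, the geometric values satisfy the hypothesis. For
them, $\ker A$ is the space of cusp forms.

\begin{nn}\label{par}
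\textbf{Freeing the parameters.} We first treat $m=0$. If
$\lambda_0<\frac14$, we keep the geometric values $d_0^\pm$, continued from the
positive axis to $\pm\Sigma$ by Lemma \ref{conn}(b). In that case the variable
$w$ below plays no role, and we put $w(\ep)=0$.

If $\lambda_0\ge\frac14$, consider
\begin{equation}\label{veps}
v_\ep=e^{N\log\ep}S=\cosh(\nu\log\ep)\,S+\frac{\sinh(\nu\log\ep)}{\nu}\,NS
\qquad\text{at }\lambda=\lambda(\ep).
\end{equation}
After passing to a subsequence, the line spanned by $v_{\ep_j}$ converges to
the line spanned by a real solution $v_\infty$. Choose $y_0$ so that neither of
the solutions $e^{c_\pm N}v_\infty$ vanishes there. Let $v^\omega$ be the
solution with Cauchy data $(\cos\omega,\sin\omega)$ at $y_0$, and let
$v^{\omega_0}$ be proportional to $v_\infty$. For $w$ in a small disc put
$$
d_0^\pm=d\bigl(e^{c_\pm N}v^\omega\bigr),\qquad
\omega=\omega_0+w+B(\lambda-\lambda_0).
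$$
Since $\det e^{c_\pm N}=1$, we have $\partial_\omega d_0^\pm<0$ for real
parameters. We fix $B$ so large that $\partial_\lambda d_0^\pm<0$ as well.
While $\lambda(\ep)\in D$, define $w(\ep)\in\mathbb R/\pi\mathbb Z$ by
requiring $v^\omega$ to be proportional to $v_\ep$ at $\lambda=\lambda(\ep)$.
This function is continuous, and $w(\ep_j)\to0$.

For the other modes, let $\mathcal B$ be the Banach space of sequences
$\delta=(\delta_m^\pm)_{m\ge1}$ in the disc algebra of $D$, with the norm
$\sup C_0^m\|\delta_m^\pm\|_\infty$ for a large constant $C_0$. For $\delta$
in a small ball put
$$
d_m^\pm=d\bigl(e^{\delta_m^\pm N}u_m\bigr).
$$
This defines an operator function $A(\ep,w,\delta)$ on $D$. It is bounded and
holomorphic in $(\ep,w,\delta)$ for $\ep\in\Sigma$, and it converges in norm
to a limit $A_0$ as $(\ep,w,\delta)\to0$. Using $\tilde u_m$ instead, we obtain
$\tilde A$ on $-\Sigma$, with the same limit. By Lemma \ref{pole} we may assume
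that $\|A_0^{-1}\|\le C/|\lambda-\lambda_0|$ on $D$. We may then assume that
$A^{-1}$ and $\tilde A^{-1}$ are uniformly bounded on $\partial D$.

For small $t$ define elements of $\mathcal B$ by
$$
\bk(t)_m^\pm=\kappa(\pm t^m),\qquad J(t)_m^\pm=\kappa(t^m)+\kappa(-t^m).
$$
By Lemma \ref{conn}, all the $d_m^\pm$ take their geometric values when
$\delta=\bk(q)$, $w=w(\ep)$ and $\lambda=\lambda(\ep)$. Expanding the
logarithm gives $J(t)=\sum_{j\ge1}X_jt^{2j}$, where
\begin{equation}\label{X}
(X_{am})_m^\pm=i(-1)^{a-1}\,\frac{\sin2\pi a\nu}{a\nu}\quad(a\ge1),
\qquad (X_j)_m^\pm=0\quad(m\nmid j).
\end{equation}

Call $F(\ep,w,\delta)$ \emph{admissible} if it is a polynomial in matrix
coefficients of the operators $\oint_{\partial D}\lambda^jA^{-1}d\lambda$,
$j\ge0$. Let $\tilde F$ be the same expression formed with $\tilde A$. For
$\ep>0$ put $F^\flat(\ep,w)=F(\ep,w,\bk(q))$.
\end{nn}

\begin{nn}\label{stokes}
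\textbf{Lemma.} {\it Let $F$ be admissible.
\begin{itemize}
\item[a)] If $F^\flat\equiv0$, then
$F(\ep,w,\bk(q)+\sum_{j\le n}\tau_jX_j)=0$ for every $n$ and all sufficiently
small $\tau\in\mathbb C^n$.
\item[b)] If $F^\flat\not\equiv0$, then $F^\flat(\ep,w(\ep))\ne0$ for a
sequence $\ep\to0$ along which $(\lambda(\ep),w(\ep))\to(\lambda_0,0)$.
\end{itemize}}
\end{nn}

\begin{proof}
By Lemma \ref{conn}(a),
\begin{equation}\label{jump}
\tilde F(\ep,w,\delta)=F(\ep,w,\delta+J(q))\qquad(|\arg\ep|<\pi/4).
\end{equation}

(a) Suppose that $H(\ep,t)$ is bounded and holomorphic for $\ep\in\Sigma$ and
small $t$, and that $H(\ep,q)=0$ for small $\ep>0$. Then $H\equiv0$. Otherwise
its first non-zero Taylor coefficient in $t$ would be $O(e^{-\pi/\ep})$,
contrary to Watson's lemma.

Let $\mathcal N$ be the set of $\delta$ with $F(\cdot,\cdot,\delta)\equiv0$. By
the observation just made, $\bk(t)\in\mathcal N$ for small $t$. Now let
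$\delta\in\mathcal N$. By (\ref{jump}), $\tilde F(\ep,w,\delta)=O(q)$ on the
positive axis, so $\tilde F(\cdot,\cdot,\delta)\equiv0$. Using (\ref{jump}) and
the observation again, we get $\delta+J(t)\in\mathcal N$ for small $t$. By
iteration,
$$
\delta+J(t_1)+\dots+J(t_n)=\delta+\sum_{j\ge1}p_jX_j\in\mathcal N,
\qquad p_j=t_1^{2j}+\dots+t_n^{2j}.
$$
Give $\tau_j$ the weight $j$. The terms of degree $2n$ in $t_1,\dots,t_n$ show
that the part of weight $n$ of the Taylor series of
$F(\ep,w,\delta+\sum\tau_jX_j)$ vanishes at $\tau_j=p_j$. Since
$p_1,\dots,p_n$ are algebraically independent, this part is zero. As $n$ is
arbitrary, (a) follows.

(b) If $\lambda_0<\frac14$, this holds because the zeros of $F^\flat$ on the
positive axis are isolated. Let $\lambda_0\ge\frac14$. Apart from $u_m$, all
ingredients of $A$ are now holomorphic at $\ep=0$. So the identity obtained
from (\ref{jump}) by exchanging $F$ with $\tilde F$ and $q$ with $1/q$ holds
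around the negative axis. The Ramis--Sibuya theorem therefore applies to the
first non-zero Taylor coefficient in $t$ of $F(\ep,w,\bk(t))$. It gives
$$
F^\flat(\ep,w)=q^a\ep^b\bigl(F_0(w)+O(\ep)\bigr)
$$
with $F_0$ holomorphic and not identically zero. The same theorem gives
$A(\ep,w,\bk(q))=A_0+O(\ep+|w|)$.

Suppose that (b) fails. Then there is a small neighbourhood $U$ of
$(\lambda_0,0)$ such that $w(\ep)=O(\ep^c)$ whenever $\ep$ is small and
$(\lambda(\ep),w(\ep))\in U$. Since $A$ is not invertible at this point, we
also have $\lambda(\ep)-\lambda_0=O(\ep^c)$. By continuity, the point then
stays in $U$ for all small $\ep$. Thus the line spanned by $v_\ep$ converges at
the rate of a power of $\ep$, and up to an error of this kind we may replace
$\nu$ in (\ref{veps}) by its limit $\nu_0\in i\mathbb R$. But then the line has
no limit if $\nu_0\ne0$, and it converges at the rate $1/|\log\ep|$ if
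$\nu_0=0$. This is a contradiction.
\end{proof}

For a given $\ep$ and $\sigma\in\mathbb C^n$, let $A(\lambda,\sigma)$ be the
operator with $w=w(\ep)$ and $\delta_m^\pm=\kappa(\pm q^m)+\sigma_m$, where
$\sigma_m=0$ for $m>n$. Put $\lambda_1=\lambda(\ep)$. By Lemma \ref{pole}, for
$e\in\mathcal E$ the function $A(\lambda,0)^{-1}e$ is regular at $\lambda_1$.
Its value there is an automorphic form $E_e$. Every automorphic form with
eigenvalue $\lambda_1$ is the sum of some $E_e$ and a cusp form.

\begin{nn}\label{stable}
\textbf{Proposition.} {\it There is an open set of parameters $\ep$,
accumulating at $0$, with the following property. Let $f$ be a cusp form with
eigenvalue $\lambda_1$, or let $f=E_e$. For every $n$ there are holomorphic
germs $\mu(\sigma)$ and $f(\sigma)$ at $0\in\mathbb C^n$, with
$\mu(0)=\lambda_1$ and $f(0)=f$, such that
$A(\mu(\sigma),\sigma)f(\sigma)$ is independent of $\sigma$. If $f=E_e$, then
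$\mu$ is constant.}
\end{nn}

\begin{proof}
Let $Z$ be either $A^{-1}$ or its restriction to $\mathcal E$. Let $\deg Z$ be
the least degree of a monic polynomial $p(\lambda)$ such that $pZ$ has no poles
in $D$. By Rouch\'e's theorem for Fredholm operators, $\deg Z$ is bounded. We
have $\deg Z\le r$ exactly when the sequences
$$
\Bigl(\oint_{\partial D}\lambda^{a+b}Z\,d\lambda\Bigr)_{a\ge0},
\qquad b=0,\dots,r,
$$
are linearly dependent. This condition is the vanishing of a family of
determinants, each of which is admissible.

Let $r$ be the maximum of $\deg Z$ for $\ep>0$, $w$ real and $\delta=\bk(q)$.
By Lemma \ref{stokes}(a), we still have $\deg Z\le r$ at
$\delta=\bk(q)+\sum\tau_jX_j$. Some determinant $F$ of size $r$ formed from the
first $r$ sequences has $F^\flat\not\equiv0$; if $r=0$, take $F=1$. Apply Lemma
\ref{stokes}(b) to the product of these determinants for the two choices of
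$Z$. We obtain an open set of $\ep$ for which $\deg Z=r$ at $w=w(\ep)$ and all
small $\tau$. By Cramer's rule the polynomial $p$ is holomorphic in $\tau$, and
by Cauchy's formula $pZ$ is holomorphic in $(\lambda,\tau)$.

Since $\lambda_1>0$, the function $\sin(2\pi\nu)/\nu$ does not vanish at
$\lambda_1$. By (\ref{X}), the substitution $\sigma=\sum_{j\le n}\tau_jX_j$ is
therefore triangular and invertible, and $(\lambda,\sigma)$ are coordinates
near $(\lambda_1,0)$. We now apply Lemma \ref{pole} at $\sigma=0$. For
$Z=A^{-1}|_{\mathcal E}$ it gives $p(\lambda_1,0)\ne0$, and we take
$f(\sigma)=Z(\lambda_1,\sigma)e$. For $Z=A^{-1}$ it shows that $\lambda_1$ is a
simple zero of $p$, so that $p$ vanishes on a graph $\lambda=\mu(\sigma)$. On
this graph $A\cdot(pZ)=0$, and the range of $pZ$ at $(\lambda_1,0)$ is the
space of cusp forms. Applying $pZ$ to a suitable fixed vector gives
$f(\sigma)$.
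\end{proof}

\section{From stability to symmetry}

We now work on a single surface $M=\Gamma\backslash\HH$. Its parameter $\ep$
is ordinary, is as in Proposition \ref{stable}, and is so small that $\Gamma^*$
permutes the lifts of the pinching geodesics. Let $\mathcal K$ be the space of
automorphic forms with eigenvalue $\lambda=\lambda_1$. Constants may depend on
$\ep$.

\begin{nn}\label{var}
\textbf{The first variation.} Let $V_m=\partial A/\partial\sigma_m$ at
$(\lambda_1,0)$. By (\ref{N}), the derivative of $d(e^{tN}v)$ at $t=0$ is
$W(v,I_{1-s})W(v,I_s)/v(y_0)^2$. Adding the even and odd parts, we get
\begin{equation}\label{V}
V_m(f,g)=2\pi\sum_{\text{collar ends}}\ \sum_{j=\pm m}
W(f_j,I_{1-s})\,W(g_{-j},I_s).
\end{equation}
Here $f_j$ is the solution of (\ref{ode}) on the inner collar whose two
boundary values are the $j$th Fourier coefficients of $f$. We regard
$V_mf=V_m(f,\cdot)$ as a distribution on $M$, supported on the boundary of the
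inner collars.

Put $\check I_s(y)=I_s(\pi/\ep-y)$. The Mehler--Dirichlet integral, and the
evaluation of $I_s$ and $I_s'$ at the midpoint, give
$$
I_s(y)=c\,\rho^{s-1}\int_0^y(\cos\ep t-\cos\ep y)^{s-1}\cosh mt\,dt,\qquad
W(\check I_s,I_s)=\frac{4^s\ep^{1-2s}\Gamma(s+\frac12)^2}
{\Gamma(s+im/\ep)\Gamma(s-im/\ep)},
$$
with $c$ independent of $m$. Hence, for $m\ge2$,
\begin{equation}\label{size}
|I_s|+|I_s'|\ll(m\rho)^Ce^{my},\qquad
|W(\check I_s,I_s)|=m^{O(1)}e^{\pi m/\ep},
\end{equation}
and the same holds with $1-s$ in place of $s$. A Wronskian may be evaluated at
any point. For $f\in\mathcal K$ we can take $y$ arbitrarily small, so its
Wronskians in (\ref{V}) are $O(e^{o(m)})$. In particular $V_m=O(e^{o(m)})$ on
$\mathcal K\times\mathcal K$.
\end{nn}

\begin{nn}\label{arcs}
\textbf{The shortest arcs.} Let $L$ be the least distance between two distinct
lifts of pinching geodesics. Define $y_*<\pi/2\ep$ by
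$\cosh(L/2)\sin\ep y_*=1$. The collars $y_*<y<\pi/\ep-y_*$ are embedded and
disjoint.

Let $\mathcal L_0$ and $\mathcal L_1$ be the geodesics $|z|=1$ and
$|z|=e^{-L}$, which are exchanged by the half-turn $\iota z=-e^{-L}/z$. Use
coordinates $(y,\vt)$ about $\mathcal L_0$, with $\vt\in\mathbb R$ vanishing on
the imaginary axis and $y\to0$ on the side of $\mathcal L_1$. Let $\mathcal A$
be the finite set of cosets $\Gamma g$ of isometries $g$ for which
$g\mathcal L_0$ and $g\mathcal L_1$ are both lifts of pinching geodesics. Each
oriented shortest arc gives two cosets, which differ by the reflection in the
arc. Let $\mathcal V$ be the finite dimensional space spanned by the functions
$fg=f\circ g$, with $f\in\mathcal K$ and $g\in\mathcal A$. Its elements are
$2\pi$-periodic in $\vt$, and for $u\in\mathcal V$ we put
$b_m(u)=W(u_m,I_{1-s})$, where $u_m$ now denotes the $m$th Fourier coefficient.

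We also need a Green operator. Let $U$ be the neighbourhood of the pinching
geodesics of radius $r_1>L/2$. We take $r_1$ so close to $L/2$ that $U$ is not
dense and no distance between lifts lies in $(L,2r_1]$. Cut off the cusps above
$U$, and impose there the boundary condition of \ref{bvp}. Choose real test
functions $\chi_j$, supported outside $\overline U$ and below the cut, which
are dual to a real basis of the cusp forms in $\mathcal K$. This is possible by
unique continuation. Then $\Delta-\lambda+\sum\chi_j\otimes\chi_j$ has a
symmetric inverse $G$. If a source $\xi$ annihilates the cusp forms, then
$G\xi$ extends to a solution of $(\Delta-\lambda)u=\xi$ on $M$ of polynomial
growth. For $\phi,f\in\mathcal K$ put
$$
[\phi,f]_{m,n}=V_m(\phi,GV_nf)=[f,\phi]_{n,m}.
$$
\end{nn}

\begin{nn}\label{green}
\textbf{Lemma.} {\it
\begin{itemize}
\item[a)] For fixed $n$, we have $[\phi,f]_{m,n}=O(e^{my_*+o(m)})$.
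\item[b)] There are $y_1<y_*$ and numbers $Q(m,n)$ such that, as $m\to\infty$
with $n\ne m$ and $n/m$ near $1$,
$$
[\phi,f]_{m,n}=Q(m,n)\sum_{g\in\mathcal A}b_m(\phi g)\,b_n(fg\iota)
+O(e^{(m+n)y_1}).
$$
Moreover $m^{-1}\log|Q(m,n)|\to2y_*$ as $m\to\infty$ and $n/m\to1$.
\end{itemize}}
\end{nn}

\begin{proof}
(a) For $m\ne n$, the coefficients of index $\pm m$ of the fixed function
$GV_nf$ solve (\ref{ode}) on $y_*<y<\pi/\ep-y_*$. Evaluate their Wronskians
near $y_*$ and use (\ref{size}).

(b) Lift the kernel $G(z,z')$ to the product of the tubes of radius $r_1$ about
two lifts of pinching geodesics. Let $G_0$ be the resolvent kernel of $\HH$,
which decays like $e^{-sd_{\rm hyp}}$. Subtract the terms $G_0(z,\gamma z')$ for
all $\gamma\in\Gamma$ which move the second tube so as to meet the first. This
sum converges, and the difference is a smooth eigenfunction in each variable.
Evaluating the Wronskians at a point of the tubes with $y<y_*$, we see that the
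difference contributes $O(e^{(m+n)y_1})$. The terms for which the two axes
coincide form a rotation invariant kernel, which contributes nothing because
$m\ne n$. There remains one double coset for each oriented shortest arc. We move
the arc so that $z$ is attached to $\mathcal L_0$ and $z'$ to $\mathcal L_1$.

Let $(y',\vt')$ be the coordinates about $\mathcal L_1$ obtained from $(y,\vt)$
by reflection in $|z|=e^{-L/2}$. The sum of $G_0$ over the stabilizer of
$\mathcal L_1$ is the resolvent kernel of the cylinder, whose Fourier
coefficients are $I_s(y'_<)\check I_s(y'_>)/2\pi W(\check I_s,I_s)$. Apply
$V_nf$ to it in the variable $z'$. At the end which faces away from
$\mathcal L_0$ the Wronskian vanishes. The other end gives the function
$$
\sum_{j=\pm n}W(f_j,I_{1-s})\,I_s(y')e^{ij\vt'}
$$
of $z$. Next, sum $I_s(y')e^{ij\vt'}$ over the stabilizer of $\mathcal L_0$, and
take the Fourier coefficient of index $l=\pm m$. On the boundary arc $|z|>1$,
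the numbers $x=\ep\vt$ and $x'=\ep\vt'$ satisfy
$$
\tanh\frac{x'}2=e^{-L}\tanh\frac x2,\qquad
\frac{dx'}{dx}=\frac1{\cosh L+\sinh L\cosh x},
$$
and $y'/(\pi/\ep-y)$ tends to $dx'/dx$. Letting $y\to\pi/\ep$, we find that the
coefficient is $C(l,j)\check I_s/2\pi\ep$, where
$$
C(l,j)=\int_{-\infty}^\infty\Bigl(\frac{dx'}{dx}\Bigr)^s
e^{i(jx'-lx)/\ep}dx=C(-l,-j).
$$
When $V_m\phi$ is applied, again only the end which faces the arc contributes.
The terms in which $j$ and $l$ have the same sign give the sum in the lemma,
with $Q(m,n)=\ep^{-1}W(\check I_s,I_s)\,C(m,n)$.

The integrand is holomorphic in the strip $-\pi<{\rm Im}\,x<0$, where
${\rm Im}\,x'<0$. If $l=m$ and $j=-n$, move the contour towards
${\rm Im}\,x=-\pi$. This gives $C(m,-n)=O(e^{-\pi m/\ep+o(m)})$, so by
(\ref{size}) the terms with opposite signs are $O(e^{o(m)})$.

For $C(m,n)$, the phase has a non-degenerate saddle on the negative imaginary
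axis, at the point where $\cosh L+\sinh L\cosh x=n/m$. In the strip,
${\rm Im}(dx'/dx)$ has the sign of ${\rm Re}\,x$. So on the horizontal line
through the saddle, the modulus of the exponential has its only maximum at the
saddle. The saddle point method thus gives a non-zero leading term, uniformly
for $n/m$ near $1$. For $n/m=1$ the saddle is at $x=-i(\pi-\ep y_*)$, where
$x'=-i\ep y_*$, and the exponential equals $e^{2my_*-\pi m/\ep}$. Together with
(\ref{size}), this proves the assertion about $Q$.
\end{proof}

\begin{nn}\label{window}
\textbf{Lemma.} {\it Let $0<\alpha<\beta$. As $T\to\infty$, we have
$\|u\|\le e^{o(T)}\max_{\alpha T\le m\le\beta T}|b_m(u)|$ uniformly for
$u\in\mathcal V$.}
\end{nn}

\begin{proof}
Otherwise, along a sequence $T\to\infty$, there are unit vectors $u^T\to u$
such that $b_m(u^T)=O(e^{-cT})$ for $\alpha T\le m\le\beta T$. With
$I=I_{1-s}$ we have
$$
W(\check I,I)\,u^T_m=b_m(u^T)\,\check I-W(u^T_m,\check I)\,I .
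$$
By (\ref{size}), the coefficients $u_m^T(1/T)$ are exponentially small in the
same range.

Let $h_{T,\vt}\in\PSL$ carry the upward unit vector at $i$ to the unit vector
in the direction $\partial_y$ at $(1/T,\vt)$. These frames are obtained from
the normals to $\mathcal L_0$ by the geodesic flow. For $|\vt|\le\eta$ they stay
within $O(\eta)$ of the image of a fixed unstable horocycle segment. By
\ref{dyn}, for any $h\in\PSL$ there are therefore $\vt_T$ such that
$\Gamma gh_{T,\vt_T}\to\Gamma gh$ for all $g\in\mathcal A$ at once. With the
appropriate orientation of $\vt$, it follows that
$$
u^T(1/T,\vt_T+X/T)\longrightarrow u(h(i+X))
$$
locally uniformly in $X\in\mathbb R$. The left side is $O(1+X^2)$. This follows
from the growth bound for automorphic forms when $|X|\le\pi T$, and from
periodicity otherwise. So the convergence holds as tempered distributions, and
the Fourier transform of $X\mapsto u(h(i+X))$ vanishes on $(\alpha,\beta)$, for
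every $h$.

Choose $h_0$ with $u(h_0i)\ne0$ and average over $h\in h_0\,{\rm SO}(2)$. The
same vanishing then holds for the spherical function
$$
\varphi(i+X)=\frac1\pi\int_{-\infty}^\infty
(1+(X-t)^2)^{-s}(1+t^2)^{s-1}dt .
$$
But for $\xi>0$ its Fourier transform is a non-zero multiple of
$K_\nu(\xi)^2$, which is a contradiction.
\end{proof}

\begin{nn}\label{ident}
\textbf{Proposition.} {\it Let $\phi\in\mathcal K$ be a cusp form. Let $f=E_e$,
or let $f\in\mathcal K$ be a real cusp form with $\partial_\lambda A(\phi,f)=0$.
Then, for all $z,z'\in\HH$,}
$$
\Theta(z,z')=\sum_{h\in\Gamma\backslash\Gamma^*}
\bigl(\phi(hz)f(hz')+f(hz)\phi(hz')\bigr)=0 .
$$
\end{nn}

\begin{proof}
We may assume $f\ne0$. For a finite sequence $\sigma$ put
$V_\sigma=\sum\sigma_mV_m$, and call $\sigma$ \emph{null} if $V_\sigma$ vanishes
on $\mathcal K\times\mathcal K$. Differentiate the identity of Proposition
\ref{stable} in a null direction $\sigma$. We have $\partial_\sigma\mu=0$; when
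$f$ is a cusp form, this follows by pairing with $f$. Hence
$A\,\partial_\sigma f=-V_\sigma f$, and so
$\partial_\sigma f+GV_\sigma f\in\mathcal K$.

Now differentiate in two null directions $\sigma,\sigma'$ and pair with $\phi$.
The term $(\partial_\sigma\partial_{\sigma'}\mu)\,\partial_\lambda A(\phi,f)$
vanishes in both cases, and we obtain
\begin{equation}\label{second}
V_\sigma(\phi,GV_{\sigma'}f)+V_{\sigma'}(\phi,GV_\sigma f)
=\sum_j\sigma_j\sigma_j'\,\frac{\partial^2A}{\partial\sigma_j^2}(\phi,f).
\end{equation}
The restrictions of the $V_m$ to $\mathcal K$ lie in the span of the first $m_0$
of them, for some $m_0$. By \ref{var}, for each $m>m_0$ there is therefore a null
direction with $\sigma_m=1$ whose other non-zero entries have index at most $m_0$
and size $O(e^{o(m)})$. Use these directions for
$$
T\le m\le(1+\eta)T,\qquad(1+2\eta)T\le n\le(1+3\eta)T .
$$
By (\ref{second}) and Lemma \ref{green}(a),
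$[\phi,f]_{m,n}+[f,\phi]_{m,n}=O(e^{ny_*+o(T)})$. If $\eta$ is small enough,
Lemma \ref{green}(b) shows that the value of $b_m\otimes b_n$ on the tensor
$$
\sum_{g\in\mathcal A}(\phi g\otimes fg\iota+fg\otimes\phi g\iota)
\in\mathcal V\otimes\mathcal V
$$
is $O(e^{-cT})$. By Lemma \ref{window}, applied in each factor, the tensor is
zero.

Since $\Gamma^*$ permutes the lifts of the pinching geodesics, the union of the
cosets in $\mathcal A$ is a disjoint union of cosets $\Gamma^*g_j$. Composing the
second factor of the tensor with $\iota$, we get
$$
\sum_j\Theta(g_jhz,g_jhz')=0\qquad\text{for all }h\in\PSL .
$$
As a function of $h$, the $j$th term is invariant under the lattice
$g_j^{-1}\Gamma^*g_j\cap\PSL$. These lattices are pairwise non-commensurable,
because $\Gamma^*$ contains all hidden symmetries. By \ref{dyn}, each term is
constant in $h$. Thus $\Theta$ depends only on $d_{\rm hyp}(z,z')$. Being an
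eigenfunction in $z$, it is a multiple of the spherical function, and so tends
to $0$ at infinity. It is also invariant in $z$ under a subgroup of finite index
in $\Gamma$. Hence $\Theta=0$.
\end{proof}

\begin{nn}
\textbf{Proof of the main theorem.} We prove the theorem for every ordinary
$\ell$. By \ref{br}, it suffices to consider one branch at a time. The results of
this section apply to that branch for uncountably many $\ep$.

\medskip\noindent{\it Proof of part (i):} We have seen that (\ref{main}) implies
that $\phi$ is a cusp form. For the converse, take $\ep$ as above and move $P$
to $\infty$. The double cosets $\mathfrak a\in\Gamma\backslash\Gamma^*/\Gamma^*_P$
correspond to distinct cusps of $M$. For $h\in\mathfrak a$, the constant term of
$f\circ h$ at $\infty$ is $f_{\mathfrak a}(c_{\mathfrak a}\,{\rm Im}\,z')$, where
$f_{\mathfrak a}$ is the constant term of $f$ in that cusp and
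$c_{\mathfrak a}>0$. Taking the constant term in $z'$ in Proposition
\ref{ident}, with $f=E_e$, we get
$$
\sum_{\mathfrak a}f_{\mathfrak a}(c_{\mathfrak a}t)
\sum_{h\in\Gamma\backslash\mathfrak a}\phi(hz)=0\qquad(t>0).
$$
This then holds for every $f\in\mathcal K$. Lemma \ref{pole} remains valid when
the collars are left in place and the cusps are cut at the heights
$c_{\mathfrak a}t_0$, with $t_0$ large. So we can choose $f\in\mathcal K$ with
arbitrary values of $(y\partial_y+i)f_{\mathfrak a}$ at these heights. Applying
$t\partial_t+i$ at $t_0$, we conclude that each inner sum vanishes. The trivial
double coset gives (\ref{main}).

For an analytic section $\phi_\ell$ of $\mathcal C_\ell$, the left side of
(\ref{main}), formed with $\Gamma^*_\ell$, is analytic in $\ell$. It vanishes for
uncountably many $\ell$, and hence for all $\ell$.

\medskip\noindent{\it Proof of part (ii):} Take $\ep$ as above. Let
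$\phi,\psi\in\mathcal K$ be non-zero real cusp forms, scaled to have the same norm
for $-\partial_\lambda A$. Proposition \ref{ident}, applied to $\phi+\psi$ and
$\phi-\psi$, gives
$$
\sum_h\phi(hz)\phi(hz')=\sum_h\psi(hz)\psi(hz').
$$
As $z'$ varies, the left side spans the real vector space generated by the
translates of $\phi$. So all these cusp forms generate the same representation
$\mathcal W$, on which $\Gamma^*$ acts through a finite group. If
$\mathcal W=\mathcal W_1\oplus\mathcal W_2$, then the components of $\phi$ are
again $\Gamma$-invariant cusp forms, and a non-zero one generates $\mathcal W$.
Hence $\mathcal W$ is irreducible.

For general $\ell$, the linear relations among the translates of an analytic basis
of $\mathcal C_\ell$ agree, off a discrete set, with the fibres of an analytic
bundle of representations of a fixed finite group. We add these discrete sets,
one for each branch, to the countable exceptional set. The isomorphism type of
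the fibres is constant, so irreducibility holds at all the remaining $\ell$.

\medskip\noindent{\it Proof of part (iii):} By \ref{sym}, the hypothesis implies
that $\Gamma^*_\ell=\Gamma_\ell$ for all $\ell$. If there is a cusp, (\ref{main})
then reads $\phi=0$. If there is none, part (ii) says that every eigenspace has
dimension one. \hfill$\Box$
\end{nn}

\begin{nn}
\textbf{Remark.} Every Teichm\"uller space of positive dimension is foliated by
degenerating families, along which one length varies and the other lengths and
twist angles are constant. By Fubini's theorem, (i) and (ii) hold for almost every
surface. The hidden symmetries of a generic surface are known \cite{Si}, and
outside the types $(0,3)$ and $(1,1)$ they satisfy $\Gamma^*_P=\Gamma_P$. The
generic absence of cusp forms conjectured by Phillips and Sarnak is thus a special
case of the Main Theorem.
\end{nn}

\begin{nn}
\textbf{Remark.} An exceptional set is unavoidable, since a family may pass through
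a congruence surface. The proof does not locate this set, and so does not decide
whether a given surface has cusp forms. We have also not treated families in which
several geodesics are pinched with different lengths.
\end{nn}

\end{document}
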